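\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\title{Cops and Robbers at long range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{inequality}[theorem]{Inequality}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\maketitle

\begin{abstract}
  In the distance-$k$ game of Cops and Robbers, the cops win by coming
  within distance $k$ of the robber.  Bonato, Chiniforooshan and
  Pra\l at conjectured that the largest number of cops needed on a
  connected $n$-vertex graph has order $\sqrt{n/k}$.  We prove this up
  to powers of $\log(n/k)$, simultaneously for all $k$.  The upper
  bound comes from an estimate which does not involve $n$: if $N$
  balls of radius $r$ cover a connected graph, then $O(\sqrt{N}\log
  N)$ cops can come within distance $3r$ of the robber.  The proof
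  uses antiblocking duality.
\end{abstract}

\section{Introduction}

The pursuit game {\em Cops and Robbers}\/ goes back to Quilliot
\cite{Qu} and to Nowakowski and Winkler \cite{NW}.  Several cops take
up positions on the vertices of a finite connected graph $G$, after
which a robber picks his own vertex.  The two sides then take turns,
beginning with the cops.  On a turn, each piece of the moving side
either crosses an edge or stays put.  Everyone sees everything, and
cops may share a vertex.  The least number of cops who can force one
of their number onto the robber's vertex is the {\em cop number}\/
$c(G)$ of Aigner and Fromme \cite{AF}.

Bonato and Chiniforooshan \cite{BC} proposed a version in which the
cops have a range $k \geq 0$, and win as soon as one of them is at
distance at most $k$ from the robber.  Write $c_k(G)$ for the number
of cops needed, so that $c_0(G) = c(G)$, and write $c_k(n)$ for the
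maximum of $c_k(G)$ over connected $n$-vertex graphs.  Bonato,
Chiniforooshan and Pra\l at \cite{BCP} proved that for $k \geq 1$,
\begin{displaymath}
  \left(\frac{n}{k}\right)^{1/2-o(1)}
  \leq c_k(n) \leq
  O\left( \frac{n}{\log\frac{2n}{k+1}} \cdot \frac{\log(k+2)}{k+1} \right),
\end{displaymath}
and conjectured that $c_k(n) = \Theta(\sqrt{n/k})$.

This is the ranged counterpart of Meyniel's conjecture (see
\cite{Frankl}) that $c_0(n) = O(\sqrt{n})$.  For many years the best
estimate for $c_0(n)$ was $n/2^{(1-o(1))\sqrt{\log_2 n}}$, due to Lu
and Peng \cite{LP} and to Scott and Sudakov \cite{SS}.  Erde
\cite{Erde} recently lowered it to $O(n^{3/4}\log n)$, and reports
that Geneson independently found essentially the same bound.  Since
$c_k(n) \leq c_0(n)$, these results apply to every range, but they
gain nothing from a large $k$, and they leave the exponent of $n/k$
undetermined.  We show that it is $1/2$.

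\begin{theorem}
  \label{thm:main}
  There are absolute constants $C$ and $m_0$ such that for all $n$ and
  all $k \geq 0$ with $m = \frac{n}{k+1} \geq m_0$,
  \begin{displaymath}
    \frac{\sqrt{m}}{\log^{12} m} \leq c_k(n) \leq C \sqrt{m} \log m.
  \end{displaymath}
\end{theorem}

\noindent \textbf{Remark.}\, The conjecture of \cite{BCP} asks for
constant factors, and we fall short of that by the logarithms shown.
These are logarithms of $m$ and not of $n$, so the theorem gives
$c_k(n) = m^{1/2+o(1)}$ however slowly $m$ grows.  At $k=0$ it
improves the bound of \cite{Erde}.  For $k \geq \log^2 n$, it shows
that $O(\sqrt{n})$ cops suffice.

\vspace{3mm}

To obtain an upper bound in terms of $m$ alone, we need a strategy
whose cost is unaffected by the order, the diameter and the degrees of
the graph.  Bose, Esperet, Hodor, Joret, Micek and Rambaud
\cite{BEHJMR} asked for sublinear bounds on the cop number in terms of
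parameters smaller than $n$, and gave one for the vertex cover number.
Once the cops have some range, a bound of square root type holds for
the distance domination number.

\begin{theorem}
  \label{thm:cover}
  If a connected graph $G$ is covered by $N$ balls of radius $r \geq
  0$, then $c_{3r}(G) \leq 50 \sqrt{N} \log(2N)$.
\end{theorem}

In particular, $O(\sqrt{\gamma}\log(2\gamma))$ cops of range 3 suffice
on a graph with domination number $\gamma$.  No such bound holds at
range 0.  The incidence graph of a projective plane of order $q$ is
dominated by the points of one line together with the lines through
one point, and it needs at least $q+1$ cops \cite{AF}.

The closest earlier argument is Erde's.  He shows that one cop can
intercept a suitably long random walk with probability
$\Omega(n^{-1/2})$, and then accounts for all of the robber's walks,
which costs a factor proportional to the diameter.  We instead compare
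the game with the one in which cop and robber exchange roles, using
Fulkerson's antiblocking duality \cite{Ful}.  This gives one cop a
guarantee which holds against every play of the robber, so that we
only have to account for the $N$ balls in which he might finish.

All logarithms are natural unless a base is shown, and the constants
implicit in $O(\cdot)$ and $\Omega(\cdot)$ are absolute.  We write
$B(v)$ for the set consisting of $v$ and its neighbors.  A few
numerical estimates are postponed to the Appendix.

\section{Preliminaries}

Let $S$ be a nonempty finite set.  A {\em corner}\/ is a
full-dimensional polytope $K \subset [0,\infty)^S$ such that $a \in K$
and $0 \leq a' \leq a$ imply $a' \in K$.  Its {\em antiblocker}\/ is
\begin{displaymath}
  K^* = \Big\{ b \in [0,\infty)^S :
  \sum_{y \in S} a_y b_y \leq 1 \text{ for all } a \in K \Big\}.
\end{displaymath}
Given finitely many corners $K_i$, let $\bigvee_i K_i$ denote the
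convex hull of their union.  Both $\bigvee_i K_i$ and $\bigcap_i K_i$
are corners.  We use the following standard facts \cite{Ful}.

\begin{fact}
  \label{fact:dual}
  If $K$ is a corner, then so is $K^*$, and $K^{**} = K$.  For
  finitely many corners $K_i$,
  \begin{displaymath}
    \Big( \bigvee_i K_i \Big)^* = \bigcap_i K_i^*
    \qquad \text{and} \qquad
    \Big( \bigcap_i K_i \Big)^* = \bigvee_i K_i^*.
  \end{displaymath}
\end{fact}

The first identity is immediate from the definition, and the second
follows by applying the first to the $K_i^*$.  The square root in our
bound comes from the next statement, a special case of a theorem of
Csisz\'ar, K\"orner, Lov\'asz, Marton and Simonyi \cite{CKLMS}.  We
include its short proof.

\begin{lemma}
  \label{lem:factor}
  For every corner $K \subset [0,\infty)^S$, there are $a \in K$ and
  $b \in K^*$ with $a_y b_y = 1/|S|$ for all $y \in S$.
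\end{lemma}

\noindent \textbf{Proof.}\, Let $a \in K$ maximize $\prod_y a_y$.  Its
coordinates are positive, as $K$ is full-dimensional.  For any $a' \in
K$, the derivative of $\sum_y \log a_y$ in the direction $a' - a$ is
at most zero, which says that $\sum_y a'_y / a_y \leq |S|$.  So the
vector with coordinates $b_y = 1/(|S| a_y)$ lies in $K^*$.  \hfill
$\Box$

\section{The labeled game}
\label{sec:label}

In this section and the next, $G$ is a connected graph of diameter
$D$, and $Z$ is a set of $N$ vertices whose balls of radius $r$ cover
$G$.  Give each vertex $v$ a {\em label}\/ $\lambda(v) \in Z$ within
distance $r$ of $v$, with $\lambda(z) = z$ for $z \in Z$.  Let
$R_t(u)$ be the set of labels of vertices within distance $t$ of $u$.

We first study an auxiliary game which lasts exactly $t$ rounds.  In
each round the robber moves first and the cops reply, and nobody is
captured.  We say that the cops {\em defend}\/ a set $S' \subset Z$ if
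they have a strategy with the following property: whenever the robber
finishes on a vertex whose label is in $S'$, some cop finishes on a
vertex with that same label.

Fix a nonempty $S \subset Z$ and a number $\beta \geq 1$.  For
vertices $u, v$, we define corners $K_t(u,v) \subset [0,\infty)^S$,
thinking of the robber at $u$ and a single cop at $v$.  Let $K_0(u,v)$
be the box $\prod_{y \in S} [0, \sigma_y(u,v)]$, where
\begin{displaymath}
  \sigma_y(u,v) =
  \begin{cases}
    1/\beta & \text{if } \lambda(u) = y \neq \lambda(v), \\
    \beta & \text{if } \lambda(v) = y \neq \lambda(u), \\
    1 & \text{otherwise.}
  \end{cases}
\end{displaymath}
For $t \geq 1$, let
\begin{equation}
  \label{eq:rec}
  K_t(u,v) = \bigcap_{u' \in B(u)} \ \bigvee_{v' \in B(v)} K_{t-1}(u',v').
\end{equation}
Informally, a vector $a \in K_t(u,v)$ is a list of promises: for each
$y$, the cop undertakes to match the label $y$ with probability about
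$a_y$, should the robber head for it.  The intersection in
\eqref{eq:rec} represents the robber's choice, and the convex hull
represents the cop's random reply.  The side length $\beta$ is there
to make the definition compatible with duality.

\begin{lemma}
  \label{lem:swap}
  For all $t, u, v$, we have $K_t(u,v)^* \subset K_t(v,u)$.
\end{lemma}

\noindent \textbf{Proof.}\, If $b \in K_0(u,v)^*$, then $b_y \leq
1/\sigma_y(u,v) = \sigma_y(v,u)$ for each $y$, which settles $t = 0$.
For $t \geq 1$, Fact \ref{fact:dual} and induction give
\begin{displaymath}
  K_t(u,v)^*
  = \bigvee_{u' \in B(u)} \ \bigcap_{v' \in B(v)} K_{t-1}(u',v')^*
  \subset \bigvee_{u' \in B(u)} \ \bigcap_{v' \in B(v)} K_{t-1}(v',u').
\end{displaymath}
For each fixed $v' \in B(v)$, the last set is contained in
$\bigvee_{u' \in B(u)} K_{t-1}(v',u')$.  The intersection of these
sets over $v'$ is $K_t(v,u)$.  \hfill $\Box$

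\vspace{3mm}

Coordinates larger than 1 occur only for labels that the robber cannot
reach.

\begin{lemma}
  \label{lem:one}
  If $a \in K_t(u,v)$ and $y \in S \cap R_t(u)$, then $a_y \leq 1$.
\end{lemma}

\noindent \textbf{Proof.}\, When $t=0$ we have $\lambda(u) = y$, so
$\sigma_y(u,v) \leq 1$.  Otherwise, choose $u' \in B(u)$ with $y \in
R_{t-1}(u')$.  By \eqref{eq:rec}, $a$ is a convex combination of
vectors from the corners $K_{t-1}(u',v')$, and by induction each of
these has $y$-coordinate at most 1.  \hfill $\Box$

\vspace{3mm}

Next, we combine the promises of several cops into a deterministic
strategy, using a potential in the manner of Erd\H{o}s and Selfridge
\cite{ES}.

\begin{lemma}
  \label{lem:team}
  Suppose that the robber starts at $u$, and that $q \leq \beta/2$
  cops start at $v_1, \ldots, v_q$.  Let $a^i \in K_t(u,v_i)$ and $S'
  \subset S$ satisfy
  \begin{displaymath}
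    \Phi = \sum_{y \in S' \cap R_t(u)} \ \prod_{i=1}^q (1 - a^i_y) < \frac{1}{2}.
  \end{displaymath}
  Then the cops defend $S'$ in the $t$-round game.
\end{lemma}

\noindent \textbf{Proof.}\, The cops maintain the hypothesis as $t$
counts down.  Suppose that $t \geq 1$ and the robber moves to $u'$.
By \eqref{eq:rec}, for each $i$ there is a random pair $(v_i', b^i)$,
with $v_i' \in B(v_i)$ and $b^i \in K_{t-1}(u',v_i')$, such that $b^i$
has mean $a^i$.  If these $q$ pairs are drawn independently, then the
expected value of the new potential is
\begin{displaymath}
  \sum_{y \in S' \cap R_{t-1}(u')} \ \prod_{i=1}^q (1 - a^i_y).
\end{displaymath}
This is at most $\Phi$, because $R_{t-1}(u') \subset R_t(u)$ and the
omitted terms are nonnegative by Lemma \ref{lem:one}.  Hence some
outcome has potential below $1/2$.  The cops move to its vertices
$v_i'$ and adopt its vectors $b^i$.

At the end, suppose that the robber has label $y \in S'$ and no cop
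does.  Then every current vector has $y$-coordinate at most $1/\beta$.
So the potential is at least $(1 - 1/\beta)^q \geq 1 - q/\beta \geq
1/2$, a contradiction.  \hfill $\Box$

\section{Upper bound}

Lemma \ref{lem:swap} says that for any two starting vertices, each
label is well served in one of the two assignments of roles.  However,
the favorable assignment may vary from label to label, and the cops
must pick their positions without knowing the robber's.  We therefore
ask one team to defend only a constant fraction of the labels.  To
keep $n$ out of the count, we also assume for now that the robber
starts in $Z$.

\begin{lemma}
  \label{lem:third}
  Let $S \subset Z$ have size $s \geq 1$, and let $t \geq D$.  It is
  possible to position $q = \lceil 4\sqrt{s}\log(2N^2) \rceil$ cops so
  that for each $u \in Z$, there is a set $S_u \subset S$ of size at
  least $s/3$ which they defend in the $t$-round game against a robber
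  starting at $u$.
\end{lemma}

\noindent \textbf{Proof.}\, Form the corners of Section
\ref{sec:label} with this $S$ and with $\beta = 2q$.  Since $t \geq
D$, we have $R_t(u) = Z$ for all $u$, so every $K_t(u,v)$ lies in
$[0,1]^S$ by Lemma \ref{lem:one}.

For each unordered pair of distinct $u, v \in Z$, Lemmas
\ref{lem:factor} and \ref{lem:swap} provide vectors $a(u,v) \in
K_t(u,v)$ and $a(v,u) \in K_t(v,u)$ whose $y$-coordinates have product
$1/s$ for every $y$.  When $u = v$, the same lemmas provide two such
vectors in $K_t(u,u)$.  We let $a(u,u)$ be their average, all of whose
coordinates are at least $1/\sqrt{s}$.  Put
\begin{displaymath}
  W(u,v) = \{ y \in S : a_y(u,v) \geq 1/\sqrt{s} \}.
\end{displaymath}
Then $W(u,v) \cup W(v,u) = S$ for all $u, v \in Z$.

Consequently, if $u$ and $v$ are drawn independently from any one
distribution on $Z$, the mean of $|W(u,v)|$ is at least $s/2$.  By the
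minimax theorem, there is a distribution $p$ on $Z$ such that
\begin{displaymath}
  \sum_{v \in Z} p(v) |W(u,v)| \geq \frac{s}{2}
  \qquad \text{for every } u \in Z.
\end{displaymath}
Let $S_u$ consist of the labels which belong to $W(u,v)$ with
probability at least $1/4$ when $v$ is drawn from $p$.  Then $s/2 \leq
|S_u| + (s - |S_u|)/4$, so $|S_u| \geq s/3$.

Now draw $v_1, \ldots, v_q$ independently from $p$.  For $y \in S_u$,
each $a_y(u,v_i)$ has mean at least $\frac{1}{4\sqrt{s}}$.  Therefore
the sum
\begin{displaymath}
  \sum_{u \in Z} \ \sum_{y \in S_u} \ \prod_{i=1}^q \big(1 - a_y(u,v_i)\big)
\end{displaymath}
has mean at most $N^2 \big(1 - \frac{1}{4\sqrt{s}}\big)^q < N^2
e^{-q/(4\sqrt{s})} \leq \frac{1}{2}$.  Fix positions for which the sum
is below $1/2$.  All of its terms are nonnegative, so Lemma
\ref{lem:team} applies to each $u \in Z$, with $S' = S_u$.  \hfill
$\Box$

\vspace{3mm}

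We now return to the real game.  We launch teams one after another,
each taking a third of the labels left by its predecessors, and all
aiming at the same final time.  Each team plays against an imaginary
robber who starts in $Z$ and trails the real one by $r$ steps.

\vspace{3mm}

\noindent \textbf{Proof of Theorem \ref{thm:cover}.}\, Let $x_0, x_1,
\ldots$ be the robber's successive positions.  By {\em turn $\tau$}\/
we mean the cops' turn which follows his choice of $x_\tau$.  Set
\begin{displaymath}
  J = \lfloor \log_{3/2} N \rfloor + 1,
  \qquad
  T = (J+1)D + r,
\end{displaymath}
and for $0 \leq j < J$ set $\tau_j = (j+1)D$ and $t_j = T - \tau_j
\geq D + r$.  Team $j$ consists of
\begin{displaymath}
  q_j = \Big\lceil 4 \sqrt{(2/3)^j N} \, \log(2N^2) \Big\rceil
\end{displaymath}
cops, placed arbitrarily at the outset.  By Inequality
\ref{ineq:count}, the teams have at most $50\sqrt{N}\log(2N)$ members
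in all.

During the game we define sets $Z = S^0 \supset S^1 \supset \cdots
\supset S^J$, where $|S^j| \leq (2/3)^j N$ and $S^j$ is known by turn
$jD$.  Suppose that $S^j$ is known.  If it is empty, team $j$ does
nothing and $S^{j+1} = \emptyset$.  Otherwise, during the $D$ turns
$jD+1, \ldots, \tau_j$, team $j$ walks to the positions given by Lemma
\ref{lem:third} for $S = S^j$ and $t = t_j$, ignoring any surplus
members.  Let $u = \lambda(x_{\tau_j})$, let $S_u$ be the set supplied
by the lemma, and put $S^{j+1} = S^j \setminus S_u$.  This set is known
by turn $(j+1)D$ and has the required size.

Since $u$ is within distance $r$ of $x_{\tau_j}$, there is a walk
(with pauses allowed) $u = w_0, w_1, \ldots, w_r = x_{\tau_j}$.
Continue it by $w_{r+i} = x_{\tau_j+i}$ for $i \geq 1$.  On turn
$\tau_j + i$ the vertex $w_i$ is known, and team $j$ replies to it
according to its strategy for defending $S_u$.  This auxiliary game
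ends on turn $T$, with the imaginary robber at $w_{t_j} = x_{T-r}$.
Note that this vertex is the same for every team.

We have $(2/3)^J N < 1$, so $S^J = \emptyset$.  Hence the label of
$x_{T-r}$ belongs to $S^j \setminus S^{j+1}$ for some $j$, and after
turn $T$ some cop of team $j$ is on a vertex with this label.  That
cop is within distance $2r$ of $x_{T-r}$, and so within distance $3r$
of $x_T$.  \hfill $\Box$

\vspace{3mm}

\noindent \textbf{Proof of the upper bound in Theorem
  \ref{thm:main}.}\, Let $G$ be connected with $n$ vertices, and let
$r = \lfloor k/3 \rfloor$.  Take a maximal set $Z$ of vertices whose
pairwise distances exceed $r$.  The balls of radius $r$ around $Z$
cover $G$.  If $|Z| \geq 2$, then the balls of radius $\lfloor r/2
\rfloor$ around $Z$ are disjoint, and by connectivity each has at
least $\lfloor r/2 \rfloor + 1 \geq (k+1)/6$ vertices.  So $|Z| \leq
\max\{1, 6m\}$, and Theorem \ref{thm:cover} gives $c_k(G) \leq
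c_{3r}(G) = O(\sqrt{m}\log m)$.  \hfill $\Box$

\section{Lower bound}

As in \cite{BCP}, we subdivide a sparse random graph on which the
robber does well.  Bollob\'as, Kun and Leader \cite{BKL} showed that
such graphs can need $n^{1/2-o(1)}$ cops.  To lose only logarithmic
factors, we adapt the weighting argument of Bradshaw, Hosseini, Mohar
and Stacho \cite{BHMS} for graphs of high girth, replacing the girth
condition by a bound on the number of short walks between two
vertices.

We work with 4-regular multigraphs, allowing loops.  Each edge gives
two opposite arcs, so four arcs leave each vertex.  A walk is {\em
  reduced}\/ if no arc is immediately followed by its opposite; the
walk of length zero is reduced.  Let $Q_j(H)$ be the maximum, over
vertices $u, v$ of $H$, of the number of reduced walks of length at
most $j$ from $u$ to $v$.  The following lemma uses a standard
exploration of a random regular graph (compare \cite{LS}).

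\begin{lemma}
  \label{lem:few-walks}
  For all large $M$, there are a connected 4-regular multigraph $H$
  with at most $M$ vertices and an integer $L \leq \log M$ such that
  $3^L \geq \frac{M}{81\log M}$ and $Q_L(H) = O(\log^{10} M)$.
\end{lemma}

\noindent \textbf{Proof.}\, Let $h$ be the largest integer with $81^h
\leq M/\log M$, and let $L = 4h$.  Choose independent uniform
permutations $\pi_1, \pi_2$ of an $M$-element set, and join each $x$
to $\pi_1(x)$ and to $\pi_2(x)$.  It is enough to bound $Q_L$ for this
multigraph, since we may then pass to a component.

Fix vertices $u, v$, possibly equal, and $j \leq 2h$.  By
breadth-first search from $\{u,v\}$, expose one at a time the edges
which have an endpoint at distance less than $j$ from $\{u,v\}$.
Fewer than $4 \cdot 3^j$ edges are exposed, and at most $4 \cdot 3^j$
vertices are reached.  Call an edge a {\em collision}\/ if it leads to
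a vertex that was already reached.  The other edges form a forest.
Given the past, each exposed edge leads to a vertex which is uniform
among at least $M - 4 \cdot 3^j \geq M/2$ possibilities, so it is a
collision with probability at most $8 \cdot 3^j / M$.  Hence the
probability of at least $x$ collisions is at most $(32 \cdot
9^j/M)^x$.

For $u = v$, $j = h$ and $x = 2$, this is at most $\frac{1024}{M\log
  M}$.  For $j = 2h$ and $x = \lceil 3\log M \rceil$, it is at most
$(32/\log M)^x \leq M^{-3}$.  By the union bound, we may fix an outcome
in which
\begin{description}
\item[(i)] the search to depth $h$ from any one vertex has at most one
  collision; and
\item[(ii)] the search to depth $2h$ from any pair has at most $3\log
  M$ collisions.
\end{description}

A reduced walk in a forest is determined by its two ends.  So by (i),
a reduced walk of length at most $h$ from $u$ to $v$ is determined by
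its sequence of crossings of the one possible collision edge.  These
crossings all have the same direction.  Indeed, between two
consecutive crossings in opposite directions there would be a closed
reduced walk in a forest, which has length zero.  Thus $Q_h \leq 2h+1
\leq \log M$.

Now let $j \in \{h, 2h\}$, and consider a reduced walk of length at
most $2j$ from $u$ to $v$.  All of its edges are exposed in the search
to depth $2h$ from $\{u,v\}$.  Let its {\em head}\/ be the shortest
initial segment containing every collision among its first $j$ steps,
and let its {\em tail}\/ be the shortest final segment containing all
of its later collisions.  The part in between lies in the forest, so
the head and tail determine the walk.  The head has length at most
$j$, and ends at $u$ or at an endpoint of a collision.  By (ii), there
are at most $7 Q_j \log M$ possible heads, and likewise for tails.
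Hence $Q_{2j} \leq (7 Q_j \log M)^2$.  This gives $Q_{2h} = O(\log^4
M)$, and then $Q_{4h} = O(\log^{10} M)$.  \hfill $\Box$

\begin{lemma}
  \label{lem:evade}
  Let $H$ be a connected 4-regular multigraph, let $L \geq 4$ and $Q =
  Q_L(H)$, and place $q \leq \frac{3^{L/2}}{9QL}$ cops on $H$.  Suppose
  that the robber then chooses a vertex, and moves first in every
  round.  He can cross an edge in each round, and be at distance at
  least 3 from all cops at the start of every round.
\end{lemma}

\noindent \textbf{Proof.}\, Define $\rho$ by $3\rho^2 =
\frac{L}{L-1}$, and give a walk of length $j$ the weight $\rho^j$.  By
Inequality \ref{ineq:rho},
\begin{equation}
  \label{ineq:rho-repeat}
  \frac{1}{3} < \rho^2 < 1,
  \qquad
  (L+1)\rho \leq L,
  \qquad
  qQ\rho^{L-1} \leq \frac{1}{3L}.
\end{equation}
When the robber is at $u$, one arc $f$ leaving $u$ will be {\em
  forbidden}.  A {\em threat}\/ consists of a cop and a reduced walk
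of length at most $L$ from $u$ to that cop which does not begin with
$f$.  The robber maintains two conditions: the threats have total
weight at most $1/3$, and every cop is at distance at least 3.

First we find a starting vertex.  For each $u$, let $w(u)$ be the
total weight of all reduced walks of length at most $L$ from $u$ to
the cops, counted once for each cop.  At most $\frac{4}{3} \cdot 3^j$
reduced walks of length $j$ end at a given cop, with equality for $j
\geq 1$.  As $3\rho > 1$, we get $\sum_u w(u) \leq \frac{4}{3} q (L+1)
(3\rho)^L$.  Counting the walks of length $L$ also shows that $H$ has
at least $\frac{4}{3} \cdot 3^L / Q$ vertices.  So some $u$ has $w(u)
\leq qQ(L+1)\rho^L \leq 1/3$.  Since $\rho^2 > 1/3$, no cop is within
distance 2 of $u$.  The robber starts there, and forbids any arc.

Suppose that both conditions hold.  Among the three permitted arcs
leaving $u$, the robber takes an arc $e$ such that the threats
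beginning with $e$ have total weight at most $1/9$.  Let $u'$ be his
new vertex, and forbid the opposite of $e$.

Consider a cop who now moves from $v$ to $v'$, and a new threat $P'$
from $u'$ to $v'$ of length $j \leq L-2$.  The walk $eP'$ is reduced.
If the cop crossed an edge, append to $eP'$ the arc by which he would
return to $v$, and cancel the last two arcs if they are opposite.  We
obtain a reduced walk $P$ from $u$ to $v$ of length at most $j+2 \leq
L$, from which $P'$ can be recovered.  Since $v \neq u$, the walk $P$
has positive length, and so it still begins with $e$.  Thus $P$ is an
old threat beginning with $e$, and the weight of $P'$ is at most
$\rho^{-2}$ times that of $P$.  The remaining new threats have length
$L-1$ or $L$, and there are at most $qQ$ of them.  By
\eqref{ineq:rho-repeat}, the new total weight is at most
\begin{displaymath}
  \frac{1}{9\rho^2} + qQ\rho^{L-1}
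  \leq \frac{L-1}{3L} + \frac{1}{3L} = \frac{1}{3}.
\end{displaymath}

Finally, take a shortest path from $u'$ to a cop's new vertex $v'$.
If it begins with the forbidden arc, then it passes through $u$, which
is at distance at least 2 from $v'$, so its length is at least 3.
Otherwise its length is again at least 3, since a threat of length at
most 2 would have weight more than $1/3$.  \hfill $\Box$

\vspace{3mm}

\noindent \textbf{Proof of the lower bound in Theorem
  \ref{thm:main}.}\, Take $H$ and $L$ from Lemma \ref{lem:few-walks}
with $M = \lfloor m/6 \rfloor$.  Replace each edge of $H$ by a path of
length $\ell = 2k+3$, a loop becoming a cycle.  The result is a
connected simple graph $G$ with at most $2M\ell \leq 6M(k+1) \leq n$
vertices.  Distances between vertices of $H$ are multiplied by $\ell$,
and every vertex of $G$ is within distance $k+1$ of a vertex of $H$.
Let
\begin{displaymath}
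  q = \left\lfloor \frac{3^{L/2}}{9 L \, Q_L(H)} \right\rfloor
  = \Omega\left( \frac{\sqrt{m}}{\log^{23/2} m} \right).
\end{displaymath}
We show that the robber evades $q$ cops of range $k$ on $G$.

Divide the game into phases of $\ell$ rounds.  At the start of each
phase, represent each cop by a nearest vertex of $H$.  Successive
representatives of one cop are at distance at most $\ell + 2(k+1) <
2\ell$ in $G$, so they are equal or adjacent in $H$.  The robber plays
the strategy of Lemma \ref{lem:evade} against the representatives,
using one phase to traverse each subdivided edge.  At the start of a
phase, every cop is at distance at least $3\ell - (k+1)$ from him.
Each piece moves $\ell$ times during the phase, so this distance never
drops below $\ell - (k+1) = k+2$.

To reach exactly $n$ vertices, attach leaves to $G$.  The robber
ignores them, and treats a cop on a leaf as standing on its neighbor.
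Hence $c_k(n) > q \geq \sqrt{m}/\log^{12} m$ once $m$ is large.  \hfill
$\Box$

\section{Concluding remarks}

We have determined $c_k(n)$ up to powers of $\log\frac{n}{k+1}$.  The
constant-factor conjecture of \cite{BCP} remains open in both
directions.  The logarithm in our upper bound arises in one place,
namely the requirement in Lemma \ref{lem:third} that a sum of at most
$N^2$ failure probabilities be below $1/2$.  Removing it from Theorem
\ref{thm:cover} would prove Meyniel's conjecture, which is the case
$r=0$.  We made no attempt to optimize the exponent 12 in the lower
bound.

It would also be interesting to know how much range is really needed
in Theorem \ref{thm:cover}.  Of the distance $3r$, we spend $2r$ on
the diameter of a ball, and $r$ on the lag of the imaginary robber.
Does the same bound hold for $c_r(G)$?  In particular, can
$\gamma^{1/2+o(1)}$ cops always come within distance 1 of the robber
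on a connected graph with domination number $\gamma$?

\appendix

\section{Numerical estimates}

\begin{inequality}
  \label{ineq:count}
  Let $N \geq 1$ and $J = \lfloor \log_{3/2} N \rfloor + 1$.  Then
  \begin{displaymath}
    \sum_{j=0}^{J-1} \Big\lceil 4\sqrt{(2/3)^j N}\,\log(2N^2) \Big\rceil
    \leq 50\sqrt{N}\log(2N).
  \end{displaymath}
\end{inequality}

\noindent \textbf{Proof.}\, Without the ceilings, the sum is at most
$22\sqrt{N}\log(2N^2)$, because $4/(1-\sqrt{2/3}) < 22$.  The ceilings
add at most $J \leq 3\log N + 1 \leq 2\log(2N^2)$.  To finish, use
$\log(2N^2) \leq 2\log(2N)$.  \hfill $\Box$

\begin{inequality}
  \label{ineq:rho}
  Let $L \geq 4$, let $\rho > 0$ satisfy $3\rho^2 = \frac{L}{L-1}$,
  and suppose that $qQ \leq \frac{3^{L/2}}{9L}$.  Then $\frac{1}{3} <
  \rho^2 < 1$, $(L+1)\rho \leq L$, and $qQ\rho^{L-1} \leq
  \frac{1}{3L}$.
\end{inequality}

\noindent \textbf{Proof.}\, We have $\frac{1}{3} < \rho^2 \leq
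\frac{4}{9}$, so $(L+1)\rho \leq \frac{2}{3}(L+1) \leq L$.  Also,
\begin{displaymath}
  \rho^{L-1}
  = 3^{-(L-1)/2} \Big(1 + \frac{1}{L-1}\Big)^{(L-1)/2}
  \leq \sqrt{3e} \cdot 3^{-L/2}
  < 3 \cdot 3^{-L/2},
\end{displaymath}
and multiplying by $qQ$ gives the last claim.  \hfill $\Box$

\end{document}
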